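\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\p{\partial}\def\dt{\partial_t}\def\ls{\lesssim}
\def\ep{\varepsilon}\def\la{\lambda}\def\dm{\mathbb D}
\def\dv{\operatorname{div}}\def\Re{\operatorname{Re}}
\def\bv{\mathbf v}\def\bw{\mathbf w}\def\by{\mathbf y}\def\bz{\mathbf z}\def\bp{\mathbf p}
\def\VV{\mathbf V}\def\HH{\mathbf H}
\def\XX{\mathbb X}\def\YY{\mathbb Y}\def\ZZ{\mathbb Z}\def\AA{\mathbb A}
\def\rr{\mathsf r}\def\rs{\mathsf s}\def\MM{\mathsf M}\def\DD{\mathsf D}
\def\en{\mathcal E}\def\LL{\mathcal L}\def\NN{\mathcal N}\def\FF{\mathcal F}
\newcommand{\nm}[1]{\Vert#1\Vert}
\newcommand{\br}[1]{\langle#1\rangle}

\begin{document}

\title{Dynamics and stability of floating bodies with contact lines}
\author{Claude}
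\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a rigid body floating freely on an incompressible viscous liquid in two or three dimensions. The liquid obeys the Navier--Stokes equations with gravity and surface tension, and slips along the hull according to the Navier condition. Its free surface meets the hull along a moving contact line at the Young angle, which may take any value in $(0,\pi)$. We prove that the problem is locally well-posed and that the second variation of the potential energy governs stability. Near a stable equilibrium, solutions are global and converge exponentially to a displaced equilibrium, while a negative direction produces nonlinear instability. For small surface tension we show that this criterion is the classical one, the sign of the metacentric height. The last result holds for general hulls and contact angles in two dimensions, and for equilibria without a meniscus in three.
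\end{abstract}

\maketitle

\section{Problem formulation}

Let $d\in\{2,3\}$ and let $\mathcal T=\mathbb T^{d-1}\times(0,L)$ be a horizontally periodic tank, with points $x=(x',x_d)$. At time $t$ a rigid body occupies $B(t)\subset\mathcal T$, the embedded image of a smooth compact connected domain in $\R^d$. We assume that its complement is connected. The body has a bounded positive density $\rho$. Its velocity $\rr(t)$ is a \emph{rigid field}, that is, an affine vector field with skew gradient.

A liquid of unit density fills $\Omega(t)\subset\mathcal T\setminus B(t)$. Its boundary consists of a free surface $\Sigma(t)$ and a solid part $\Sigma_s(t)$, which is the union of the bottom of the tank and the wetted hull $\Sigma_B(t)$. The two parts meet along the contact line $\Gamma(t)\subset\p B(t)$. We write $n$ and $n_B$ for the outward normals of $\Omega(t)$ and $B(t)$, $\nu$ for the outward conormal of $\Sigma(t)$, and $H=\dv_\Sigma n$. Rigid fields attached to the body are understood to be zero on the bottom.

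The gravity $g$, surface tension $\sigma$, viscosity $\mu$ and slip coefficient $\beta$ are positive constants. The Young angle is a smooth function $\theta:\p B\to(0,\pi)$ carried by the body; it may of course be constant. With $\dm u=\nabla u+\nabla u^T$ and $S(P,u)=PI-\mu\dm u$, the velocity and pressure satisfy
\begin{equation}\label{fluid}
\begin{cases}
\dt u+u\cdot\nabla u+\dv S(P,u)=-ge_d,\quad \dv u=0&\text{in }\Omega(t),\\
S(P,u)n=\sigma Hn,\quad V_\Sigma=u\cdot n&\text{on }\Sigma(t),\\
(u-\rr)\cdot n=0,\quad \big(S(P,u)n-\beta(u-\rr)\big)_{\tan}=0&\text{on }\Sigma_s(t),\\
n\cdot n_B=\cos\theta&\text{on }\Gamma(t),
\end{cases}
\end{equation}
where $V_\Sigma$ is the normal speed of the surface. The body is driven by its weight, the fluid stress, and the pull of the surface along the contact line. Thus for every rigid field $\rs$,
\begin{equation}\label{body}
\int_{B(t)}\rho\,(\dt\rr+\rr\cdot\nabla\rr+ge_d)\cdot\rs=\int_{\Sigma_B(t)}S(P,u)n\cdot\rs-\sigma\int_{\Gamma(t)}\nu\cdot\rs .
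\end{equation}
No translation or rotation of the body is constrained.

\subsection{Background and model discussion}

The statics of floating bodies go back to Archimedes. Bouguer \cite{Bou} and Euler \cite{Eu} found the stability test that is still used for ships: the center of mass must lie below the metacenter. This test concerns the potential energy and takes no account of the motion of the liquid. For static theories that include capillarity, see \cite{BF,Mc}.

The dynamic theory began with the linear potential flow model of John \cite{Jo}, for which Ursell \cite{Ur} studied the return to equilibrium. Lannes \cite{La} formulated the nonlinear problem. Existence theorems have since been proved for depth-averaged models: the shallow water equations \cite{IL,Boc}, the Boussinesq equations \cite{BL}, and a one-dimensional viscous model with a vertically moving body \cite{MSTT}. We know of no nonlinear existence or stability theorem for a freely floating body coupled to the full equations of fluid motion. The main obstruction is the contact line, where the fluid domain has an edge and the velocity has little regularity.

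For viscous contact lines on a \emph{fixed} solid more is known. In two dimensions, with a law relating the speed of the contact point to its angle, stability was proved by Guo--Tice \cite{GT18,GT24} for vessels and by Tice--Wu \cite{TW} for Stokes drops; see also \cite{GTWYZ,Ya}. In three dimensions Guo--Tice--Yang \cite{GTY} obtained a priori decay estimates in a vessel, leaving the construction of solutions open. With a prescribed angle, as in \eqref{fluid}, local well-posedness is known for a right angle \cite{Wa}, and for two-dimensional Stokes flow at small angles \cite{GKLMS}. The purpose of this paper is to let the solid float, and to decide whether the hydrostatic test predicts the behavior of the coupled system.

\subsection{Energy-dissipation structure}

The potential energy is $\en=\en_g+\sigma\en_c$, where
\[
\en_g=g\int_\Omega x_d+g\int_B\rho x_d,\qquad \en_c=|\Sigma|-\int_{\Sigma_B}\cos\theta .
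\]
Call a pair $(\varphi,\rs)$ \emph{admissible} if $\rs$ is rigid, $\dv\varphi=0$, and $(\varphi-\rs)\cdot n=0$ on $\Sigma_s$. If $\nu_B$ is the outward conormal of $\Sigma_B$, the variation of $\en$ along such a pair is
\begin{gather}
\delta\en=\mathcal K(\varphi,\rs)+\sigma\int_\Gamma(n\cdot n_B-\cos\theta)\,\nu_B\cdot(\varphi-\rs),\label{variation}\\
\mathcal K(\varphi,\rs)=\sigma\int_\Sigma H\varphi\cdot n+\sigma\int_\Gamma\nu\cdot\rs+g\int_\Omega\varphi_d+g\int_B\rho\,\rs_d.\notag
\end{gather}
Integration by parts shows that the momentum equation, the stress conditions and \eqref{body} together say that, for all admissible pairs,
\begin{multline}\label{weak}
\int_\Omega(\dt u+u\cdot\nabla u)\cdot\varphi+\int_B\rho(\dt\rr+\rr\cdot\nabla\rr)\cdot\rs\\
+\frac\mu2\int_\Omega\dm u:\dm\varphi+\beta\int_{\Sigma_s}(u-\rr)\cdot(\varphi-\rs)+\mathcal K(\varphi,\rs)=0 .
\end{multline}
We use this form throughout. For regular solutions, the choice $(\varphi,\rs)=(u,\rr)$ gives
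\[
\frac d{dt}\Big(\frac12\int_\Omega|u|^2+\frac12\int_B\rho|\rr|^2+\en\Big)+\frac\mu2\int_\Omega|\dm u|^2+\beta\int_{\Sigma_s}|u-\rr|^2=0 .
\]

\subsection{Equilibrium}

A configuration $(B,\Omega)$ is \emph{regular} if $\Omega$ is connected and $\Sigma$ is a smooth compact connected hypersurface that avoids $\p\mathcal T$ and meets the hull transversally along $\p\Sigma=\Gamma\neq\emptyset$. An \emph{equilibrium} is a regular configuration that is critical for $\en$ at fixed liquid volume. By \eqref{variation} it satisfies Young's law, the last equation in \eqref{fluid}.

A \emph{hydrostatic equilibrium} is a regular configuration with a horizontal surface that obeys Archimedes' laws. That is, the mass of the body equals the volume of its immersed part $B^-$, and its center of mass $x_G$ lies on the vertical through the centroid $x_B$ of $B^-$. Let $\Pi$ be the section of $B$ by the plane of the surface, and let $x'_\Pi$ be its centroid. The \emph{metacentric height} is
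\begin{equation}\label{GM}
GM=\frac1{|B^-|}\min_{|\alpha|=1}\int_\Pi\big(\alpha\cdot(x'-x'_\Pi)\big)^2dx'-(x_G-x_B)\cdot e_d .
\end{equation}

\subsection{Geometric reformulation}

Fix a regular reference configuration $(B,\Omega)$, and put $\mathcal O=\mathcal T\setminus B$. Our change of variables is built from three flows.

\begin{itemize}
\item By transversality there is a smooth field $X$ on $\overline{\mathcal O}$, tangent to $\p\mathcal O$, with $X\cdot n=1$ on $\Sigma$. Multiplying it by a positive function, found by solving an ODE along its flow lines, we arrange that $\dv X=0$ near $\Sigma$. Then $(p,\zeta)\mapsto e^{\zeta X}p$ identifies $\Sigma\times(-\zeta_0,\zeta_0)$ with a collar of $\Sigma$ in $\overline{\mathcal O}$. In the collar the volume element is $dA\,d\zeta$, the liquid is $\{\zeta<0\}$, and the hull is $\{p\in\Gamma\}$.

\item Let $m=d(d+1)/2$. Choose smooth solenoidal fields $W_1,\dots,W_m$ that vanish near $\p\mathcal T$ and form a basis of the rigid fields near $B$; they are obtained by cutting off stream functions or vector potentials. Write $Wq=\sum q_kW_k$ and $\Psi_q=e^{Wq}$. For small $q$, the map $\Psi_q$ preserves volume and is a rigid motion near $B$.

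\item Let $u^\circ$ be a smooth solenoidal field on $\overline{\mathcal O}$, tangent to $\p\mathcal O$. It absorbs a large initial velocity. Near an equilibrium we take $u^\circ=0$.
\end{itemize}

A function $h$ on $\Sigma$ has an extension $\bar h$ to $\Omega$, supported in the collar (Lemma \ref{extension}). We set
\[
\Theta(t,x,q,\zeta)=\Psi_q\circ e^{tu^\circ}\circ e^{\zeta X}(x),\qquad \Phi(t,x)=\Theta\big(t,x,q(t),\bar h(t,x)\big),
\]
and we look for $B(t)=\Psi_{q(t)}(B)$ and $\Omega(t)=\Phi(t,\Omega)$. The map $\Phi(t,\cdot)$ is a diffeomorphism when $|q|+\nm{\bar h}_{C^1}\le r_0$, for a small fixed $r_0$. The liquid volume is $|\Omega|+\int_\Sigma h$, so we require $\int_\Sigma h=0$. The chain rule gives
\begin{equation}\label{chain}
F:=\nabla\Phi=\nabla_x\Theta\,(I+X\otimes\nabla\bar h),\qquad J:=\det F=1+X\cdot\nabla\bar h,\qquad \p_\zeta\Theta=J^{-1}FX .
\end{equation}
Here and below, derivatives of $\Theta$ are partial derivatives evaluated at $(t,x,q,\bar h)$.

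We represent the velocity and the test fields in the form
\begin{equation}\label{UXi}
u\circ\Phi=U:=J^{-1}Fv+\dt\Theta+\p_q\Theta\,c,\qquad \varphi\circ\Phi=\Xi:=J^{-1}Fw+\p_q\Theta\,b,
\end{equation}
where $c=\dt q$ and $b\in\R^m$. The Piola transform $v\mapsto J^{-1}Fv$ preserves the flux through every hypersurface. The other terms in \eqref{UXi} are the velocities of volume-preserving motions that carry the hull along. Hence admissibility means exactly that $v$ and $w$ are solenoidal in $\Omega$ and tangent to $\Sigma_s$. By \eqref{chain},
\[
U-\dt\Phi=J^{-1}F(v-\dt\bar h\,X).
\]
The kinematic condition therefore becomes the \emph{linear} equation $\dt h=v\cdot n$ on $\Sigma$.

\subsection{Perturbation form}

In these coordinates the potential energy is
\[
\en=\int_\Sigma E(t,p,q,h,\nabla h)+\int_\Gamma E_\Gamma(t,p,h)+E_0(t,q),
\]
with smooth integrands. The function $E$ is $\sigma$ times the area element of the graph, plus $g\int_0^h\Theta_d\,d\zeta$. It is strictly convex in its last argument $\xi$. When $t$, $q$ and $h$ vanish, the area element is $((1+X\cdot\xi)^2+|\xi|^2)^{1/2}$, so $E_{\xi\xi}=\sigma I$ at the reference configuration.

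A variation $\delta h$ moves the surface with flux $\delta h\,dA$, tangentially to the hull. Comparing with \eqref{variation}, we see that $E_h-\dv_\Sigma E_\xi=(\sigma H+gx_d)\circ\Phi$, and that Young's law is the natural boundary condition
\[
\mathcal C(t,h):=E_\xi\cdot\nu+\p_hE_\Gamma=0\quad\text{on }\Gamma .
\]
This condition does not involve $q$, because $\Psi_q$ is rigid near $B$.

Write $\bv=(v,c)$, $\bw=(w,b)$, $\by=(h,q)$, $\bz=(\bv,\by)$ and $\gamma\bv=(v\cdot n|_\Sigma,c)$. The problem \eqref{fluid}--\eqref{body} becomes
\begin{equation}\label{system}
\NN(\bz):=\big(\FF(\bz),\ \dt\by-\gamma\bv,\ \mathcal C(t,h)\big)=0 .
\end{equation}
Here $\FF$ is the left side of \eqref{weak}. With $\dm_FU=\nabla UF^{-1}+F^{-T}\nabla U^T$, it reads
\begin{equation}\label{F}
\begin{aligned}
\br{\FF,\bw}={}&\int_\Omega\big(J\dt U+\nabla U(v-\dt\bar hX)\big)\cdot\Xi+\int_B\rho\,\dt(\p_q\Psi_q\,c)\cdot\p_q\Psi_q\,b\\
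&+\frac\mu2\int_\Omega J\,\dm_FU:\dm_F\Xi+\beta\int_{\Sigma_s}|JF^{-T}n|\,(J^{-1}Fv+\dt\Theta)\cdot J^{-1}Fw\\
&+\br{E_h-\dv_\Sigma E_\xi,\ w\cdot n}+\p_q\en\cdot b .
\end{aligned}
\end{equation}
We multiply all coefficients by a cutoff in $(q,\bar h,\nabla\bar h)$ that equals $1$ where $|q|+|\bar h|+|\nabla\bar h|\le 2r_0$. Then $\NN$ is defined for arguments of any size.

The inertia and dissipation of the reference configuration are the forms
\begin{align*}
\MM(\bv,\bw)&=\int_\Omega(v+Wc)\cdot(w+Wb)+\int_B\rho\,Wc\cdot Wb,\\
\DD(\bv,\bw)&=\frac\mu2\int_\Omega\dm(v+Wc):\dm(w+Wb)+\beta\int_{\Sigma_s}v\cdot w .
\end{align*}
Suppose that the reference configuration is an equilibrium and $u^\circ=0$. Then $\NN(0)=0$, and $\LL=D\NN(0)$ has the form
\begin{equation}\label{L}
\LL\bz=\big(\MM\dt\bv+\DD\bv+\gamma^*\mathsf K\by,\ \dt\by-\gamma\bv,\ \mathsf Ch\big).
\end{equation}
Here $\mathsf K\by-\sigma(-\Delta h,q)$ is of first order, and $\mathsf Ch-\sigma\p_\nu h$ is of order zero. The \emph{second variation} $Q=D^2\en(0)$ satisfies Green's formula
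\begin{equation}\label{green}
\br{\mathsf K\by,\by'}+\int_\Gamma(\mathsf Ch)\,h'=Q(\by,\by').
\end{equation}

\section{Main results and discussion}

\subsection{Function spaces}

For $s\ge0$, the space $H^{-s}$ on $\Omega$ or $\Sigma$ is the dual of $H^s$. For $0\le s\le2$, let $V^s$ be the closure in $H^s(\Omega)$ of the solenoidal $H^2$ fields tangent to $\Sigma_s$. We put
\[
\VV^s=V^s\times\R^m,\qquad \HH^s=\Big\{h\in H^s(\Sigma):\int_\Sigma h=0\Big\}\times\R^m .
\]
The space $\VV^{-s}$ is the dual of $\VV^s$, and $\VV^0$ is identified with its dual.

We will need one extra derivative in the tangential directions. Let $Z_1,\dots,Z_K$ generate the module of smooth vector fields on $\overline\Omega$ that are tangent to both $\Sigma$ and $\Sigma_s$. Their flows $\phi_\tau$ act by pullback $\phi_\tau^*$ on all our spaces. They act by composition on functions on $\Omega$ and $\Gamma$, by the Piola transform on $V^s$, as densities on $h$, trivially on $\R^m$, and by duality on dual spaces. In particular $\gamma\phi_\tau^*=\phi_\tau^*\gamma$. For any such Hilbert space $\mathcal H$, we let $\mathcal H_*$ be the common domain of the $K$ generators, with the graph norm. For example, $H^s_*$ consists of the $f\in H^s$ with all $Z_kf\in H^s$, and we write $\nm f_{s,*}$ for its norm.

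Theorem \ref{gain} provides a number $\ep_0\in(0,1/8]$, depending on the reference configuration and the physical constants. Fix $0<\ep\le\ep_0/2$ and put $\kappa=(1+\ep)/2$. Writing $H^a\mathcal H=H^a(\R_t;\mathcal H)$, we define
\begin{align*}
\XX&=\big(H^\kappa\VV^{1+\ep}\cap H^{1+\ep}\VV^0\big)_*\times\big(H^\kappa\HH^{3/2+\ep}\cap H^{1+\kappa}\HH^{1/2+\ep}\big)_*,\\
\YY&=\big(H^\kappa\VV^{-1+\ep}+H^\ep\VV^0\big)_*\times H^\kappa\HH^{1/2+\ep}_*\times\mathbb G,\\
\mathbb G&=\big(H^\kappa H^\ep(\Gamma)\cap H^{\kappa+\ep}L^2(\Gamma)\big)_*,\qquad \ZZ=\VV^{1+2\ep}_*\times\HH^{3/2+2\ep}_* .
\end{align*}
Spaces of restrictions to an interval $I$ are written $\XX(I)$ and $\YY(I)$. A left subscript $0$ indicates the elements that vanish for $t<0$.

A \emph{solution} is a $\bz$, locally in $\XX$, that satisfies \eqref{system} and $|q|+\nm{\bar h}_{C^1}\le r_0$. Since $H^{1+\ep}_*\subset C^0(\overline\Omega)$ by Lemma \ref{products}, the map $\Phi$ is then $C^1$ in space and time and $u$ is continuous. The kinematic condition and Young's law hold pointwise, and \eqref{weak} holds for almost every $t$. Initial data $\bz_0\in\ZZ$ are \emph{compatible} if they satisfy Young's law, $\mathcal C(0,h_0)=0$. No other compatibility condition is needed.

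\subsection{Main theorems}

We begin with local well-posedness. Consider any regular configuration satisfying Young's law, and any smooth admissible initial velocity $(u_0,Wc_0)$. By Lemma \ref{scale} we may take $u^\circ$ to be an extension of $u_0-Wc_0$. This state then has coordinates $\bz^\circ=((0,c_0),0)$.

\begin{theorem}\label{local}
There are $T,\delta>0$ such that each compatible $\bz_0$ with $\nm{\bz_0-\bz^\circ}_\ZZ<\delta$ is the initial value of a unique solution $\bz\in\XX(0,T)$. The map $\bz_0\mapsto\bz$ is Lipschitz.
\end{theorem}

Now let the reference configuration be an equilibrium, with $u^\circ=0$. Let $\mathcal J$ be the null space of $Q$ on $\HH^1$. It always contains the horizontal translations. We call the equilibrium \emph{normally stable}, as in \cite{PSZ}, if two conditions hold:
\begin{itemize}
\item $Q\ge0$ on $\HH^1$;
\item there is a smooth family of equilibria $\by_a$ with the same liquid volume, defined for small $a\in\R^{\dim\mathcal J}$, such that $\by_a|_{a=0}=0$ and $\p_a\by_a|_{a=0}$ is an isomorphism onto $\mathcal J$.
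\end{itemize}
The second condition is automatic if $\mathcal J$ contains only translations.

\begin{theorem}\label{stable}
Let the equilibrium be normally stable. There are $\delta,\omega>0$ such that each compatible $\bz_0$ with $\nm{\bz_0}_\ZZ<\delta$ is the initial value of a unique global solution. Moreover, there is an equilibrium $\by_a$ such that
\[
|a|+\nm{e^{\omega t}(\bv,\by-\by_a)}_{\XX(0,\infty)}+\sup_{t\ge0}e^{\omega t}\big(\nm{\bv(t)}_{1+\ep,*}+\nm{\by(t)-\by_a}_{3/2+\ep,*}\big)\ls\nm{\bz_0}_\ZZ .
\]
\end{theorem}

\begin{theorem}\label{unstable}
Suppose that $Q(\by,\by)<0$ for some $\by\in\HH^1$. Then there are $\la_*>0$ and a solution on $(-\infty,0)$ with $\nm{\bz(t)}_\ZZ\ls e^{\la_*t}$ and $\en(\by(0))<\en(0)$.
\end{theorem}

Thus, in the second case, arbitrarily small disturbances carry the system to one fixed state whose potential energy is strictly below that of the equilibrium and of all its translates. Our last theorem relates the two cases to \eqref{GM}.

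\begin{theorem}\label{meta}
Consider a hydrostatic equilibrium with $GM\ne0$. If $d=2$, let $\theta$ be arbitrary. If $d=3$, assume that the horizontal surface satisfies Young's law. There is $\sigma_0>0$, independent of $\mu$ and $\beta$, such that for $0<\sigma<\sigma_0$ there is an equilibrium with the same liquid volume and the following properties.
\begin{enumerate}
\item It converges uniformly to the hydrostatic equilibrium as $\sigma\to0$, and coincides with it if $d=3$.
\item If $GM>0$, it is normally stable, and the family $\by_a$ consists of its horizontal rigid displacements. Hence Theorem \ref{stable} applies.
\item If $GM<0$, Theorem \ref{unstable} applies.
\end{enumerate}
\end{theorem}

We make three remarks. First, the data with $\bv_0=0$, $h_0=0$ and $q_0$ small are compatible. So Theorem \ref{stable} covers the return to equilibrium experiment, in which the body is displaced and released from rest. Second, Theorems \ref{local}--\ref{unstable} allow menisci of any size in both dimensions. The extra hypothesis for $d=3$ enters only in Theorem \ref{meta}; it holds, for example, for a wall-sided hull with $\theta=\pi/2$. Third, we do not treat friction at the contact line, the case $\sigma=0$, or the case $GM=0$, and our constants are not uniform as $\sigma\to0$.

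The strategy comes from Tice--Wu \cite{TW}, who build on Guo--Tice \cite{GT18}. The dissipation controls the velocity but not the configuration. In \cite{TW} the positions of the endpoints of the drop are built into the change of variables. They are then controlled together with the surface, in $H^{3/2}$, by testing the weak formulation with extensions of functions on the surface. Conservation of mass makes the second variation coercive up to a shift. Here the position of the body takes the place of the endpoints, and the same test gives Theorem \ref{energy}.

To pass from that estimate to solutions, we choose coordinates in which the kinematic equation and the volume constraint are exactly linear. We then replace the corner analysis of \cite{GT18,TW} by \v Sne\u\i berg's perturbation argument \cite{Sn}, which gains $\ep$ derivatives at every contact angle. One tangential derivative reduces the product estimates to two-dimensional ones, an idea used in \cite{GTY}. The Laplace transform in time follows Beale \cite{Be}. Piola transforms and truncated rigid motions are standard for moving domains; see \cite{IW,Ta}.

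Section \ref{sec:lin} treats the linear problem and Section \ref{sec:nl} the nonlinear terms. Section \ref{sec:wp} proves Theorems \ref{local}--\ref{unstable}, and Section \ref{sec:meta} proves Theorem \ref{meta}. The appendix collects the analytic tools.

\section{Linear analysis}\label{sec:lin}

In this section spaces are complexified and forms are extended as Hermitian forms. Let $\br\la=1+|\la|$. By Lemma \ref{scale} there is a self-adjoint operator $A\ge1$ on $\VV^0$ with $D(A^{s/2})=\VV^s$ for $0\le s\le2$. For $|s|\le2$ we set
\[
\nm\bv_{s,\la}=\nm{(A+\br\la)^{s/2}\bv}_0 .
\]
Let $\Lambda^2$ act as the Neumann Laplacian $-\Delta_\Sigma$ on functions of mean zero, and as the identity on $\R^m$. It is strictly positive because $\Sigma$ is connected. We write $|\by|_s=\nm{\Lambda^s\by}_0$. By \cite{Gr}, with equivalent norms,
\begin{equation}\label{domains}
D(\Lambda^s)=\HH^s\quad(0\le s<\tfrac32),\qquad D(\Lambda^s)=\{\by\in\HH^s:\p_\nu h=0\}\quad(\tfrac32<s\le2).
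\end{equation}
Thus $\gamma:\VV^s\to D(\Lambda^{s-1/2})$ is bounded for $1/2<s<2$.

The form $\MM$ is coercive on $\VV^0$. If $\DD(\bv,\bv)=0$, then $v+Wc$ is rigid in $\Omega$ and vanishes on the bottom, so it is zero. Then $Wc=0$ on $\Sigma_B$, and so $\bv=0$. By Korn's inequality and compactness, $\DD$ is coercive on $\VV^1$.

\subsection{Test fields}

\begin{lemma}\label{test}
There is a linear map $R:\HH^{1/2}\to\VV^1$ with $\gamma R=I$, $\nm{R\by}_1\ls|\by|_{1/2}$ and $\nm{R\by}_0\ls|\by|_{-1/2}$.
\end{lemma}

\begin{proof}
Choose $\chi\in C_c^\infty(\R)$ with $\chi(0)=1$, and put $\psi(\zeta)=\chi(\zeta\Lambda)h$. If the support of $\chi$ is small, then $\psi=0$ for $\zeta<-\zeta_0/2$. In collar coordinates define
\[
w=\psi\,\p_\zeta+\nabla_\Sigma\Lambda^{-2}\p_\zeta\psi,\qquad R(h,q)=(w,q).
\]
The volume element is $dA\,d\zeta$, so $\dv w=0$. The Neumann condition makes $w$ tangent to the hull, and $w\cdot n=h$ on $\Sigma$. The spectral theorem gives
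\[
\int\nm{\Lambda^{s-k}\p_\zeta^k\psi}_0^2\,d\zeta\ls\nm{\Lambda^{s-1/2}h}_0^2\qquad\text{for all }s\text{ and }k .
\]
Both bounds follow from this and \eqref{domains}.
\end{proof}

\subsection{Energy and free surface estimates}

We first study the principal part of the linearized system, with homogeneous contact condition:
\[
\LL_N(\la)\bz=\big(\la\MM\bv+\DD\bv+\sigma\gamma^*\Lambda^2\by,\ \la\by-\gamma\bv\big).
\]

\begin{theorem}\label{energy}
For $\Re\la\ge1$, the map $\LL_N(\la):\VV^1\times D(\Lambda^{3/2})\to\VV^{-1}\times D(\Lambda^{1/2})$ is invertible. If $\LL_N(\la)\bz=(f,k)$, then, uniformly in $\la$,
\[
N:=\nm\bv_{1,\la}+|\by|_{3/2}+|\la||\by|_{1/2}\ \ls\ \nm f_{-1,\la}+|k|_{1/2}=:Y .
\]
\end{theorem}

\begin{proof}
\emph{Step 1: Energy estimate.} Put $\varrho=(NY)^{1/2}+Y$. Testing the first equation with $\bv$ and using $\gamma\bv=\la\by-k$, we get
\begin{equation}\label{id}
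\big|\la\MM(\bv,\bv)+\DD(\bv,\bv)+\sigma\bar\la|\by|_1^2\big|\ls NY .
\end{equation}
The real part gives $\nm\bv_1\ls\varrho$. The second equation then gives $|\la||\by|_{1/2}\ls\varrho$, and hence $|\la||\by|_1^2\le|\la||\by|_{1/2}|\by|_{3/2}\ls\varrho N$. Returning to \eqref{id}, we find $|\la|\nm\bv_0^2\ls\varrho^2+\varrho N$. Therefore $\nm\bv_{1,\la}\ls\varrho+(\varrho N)^{1/2}$.

\emph{Step 2: Free surface estimate.} Test with $\bw=R\Lambda\by$. By Lemma \ref{test}, $\nm\bw_{1,\la}\ls|\by|_{3/2}+|\la|^{1/2}|\by|_{1/2}\ls N$. Thus
\[
\sigma|\by|_{3/2}^2=\br{f,\bw}-\la\MM(\bv,\bw)-\DD(\bv,\bw)\ls(Y+\nm\bv_{1,\la})N .
\]
Altogether $N^2\ls\varrho^2+\varrho N+\varrho^{1/2}N^{3/2}$. This gives $N\ls\varrho$, and then $N\ls Y$.

\emph{Step 3: Existence.} By the method of continuity it suffices to show that $\LL_N(1)$ has dense range. Let $k\in\HH^1$, and consider the space
\begin{equation}\label{W}
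\mathcal W=\{\bw\in\VV^1:\gamma\bw\in\HH^1\},
\end{equation}
which is dense in $\VV^1$. The Lax--Milgram theorem gives $\bv\in\mathcal W$ such that, with $\by=\gamma\bv+k$,
\[
\MM(\bv,\bw)+\DD(\bv,\bw)+\sigma(\Lambda\by,\Lambda\gamma\bw)=\br{f,\bw}\qquad\text{for all }\bw\in\mathcal W .
\]
Take $\bw=R\Lambda\by_j$, where the $\by_j$ are the spectral truncations of $\by$. This bounds $|\by_j|_{3/2}$ uniformly in $j$. Hence $\by\in D(\Lambda^{3/2})$, and $\LL_N(1)\bz=(f,k)$.
\end{proof}

\subsection{Gain of regularity}

Theorem \ref{energy} just fails to control the slope of the surface at $\Gamma$. We now improve it. Let
\[
\LL_0(\la)\bz=\big(\la\MM\bv+\DD\bv+\sigma\gamma^*(-\Delta h,q),\ \la\by-\gamma\bv,\ \sigma\p_\nu h\big).
\]
Let $\mathcal X_\la$ and $\mathcal Y_\la$ be the starred versions of the spaces with norms
\begin{gather*}
\nm\bv_{1+\ep,\la}+\nm\by_{3/2+\ep}+\br\la\nm\by_{1/2+\ep}\qquad\text{and}\\
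\nm f_{-1+\ep,\la}+\nm k_{1/2+\ep}+\nm j_{H^\ep(\Gamma)}+\br\la^\ep\nm j_{L^2(\Gamma)} .
\end{gather*}
Our choice of $\kappa$ gives $\nm\bz_\XX^2\approx\int\br\tau^{2\kappa}\nm{\hat\bz(\tau)}^2_{\mathcal X_{i\tau}}d\tau$, and likewise for $\YY$.

\begin{theorem}\label{gain}
There is $\ep_0\in(0,1/8]$ such that for each $0<\ep\le\ep_0$ the maps $\LL_0(\la):\mathcal X_\la\to\mathcal Y_\la$ and their inverses are bounded uniformly for $\Re\la\ge1$.
\end{theorem}

\begin{proof}
\emph{Step 1: Perturbing the exponent.} Let $\mathsf W=\operatorname{diag}((A+\br\la)^{1/2},\Lambda)$. Let $X^0$ and $Y^0$ be the spaces of Theorem \ref{energy}, with Hilbert norms equivalent to $N$ and $Y$ and defined spectrally. Put $X^\alpha=\mathsf W^{-\alpha}X^0$ and $Y^\alpha=\mathsf W^{-\alpha}Y^0$.

For $|\alpha|\le1/4$ the map $\LL_N(\la):X^\alpha\to Y^\alpha$ is bounded uniformly in $\la$. Indeed,
\[
\nm{\la\MM\bv}_{-1+\alpha,\la}\ls\br\la^{(1+\alpha)/2}\nm\bv_0\le\nm\bv_{1+\alpha,\la}.
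\]
The form $\DD$ is bounded on $\VV^{1+\alpha}\times\VV^{1-\alpha}$, because $\nabla:H^{1\pm\alpha}\to H^{\pm\alpha}$. The remaining terms are controlled by $\gamma:\VV^{1\pm\alpha}\to D(\Lambda^{1/2\pm\alpha})$.

Imaginary powers of $\mathsf W$ are unitary. So $\alpha\mapsto\mathsf W^\alpha\LL_N(\la)\mathsf W^{-\alpha}$ is a bounded family of maps $X^0\to Y^0$ on the strip $|\Re\alpha|\le1/4$. It is holomorphic, as one sees by testing on vectors of compact spectral support. By Cauchy's estimate it differs from $\LL_N(\la)$ by at most $C|\alpha|$ for $|\alpha|\le1/8$, with $C$ independent of $\la$. Theorem \ref{energy} and a Neumann series now give uniform invertibility from $X^\ep$ to $Y^\ep$ for $\ep\le\ep_0$.

\emph{Step 2: The contact condition.} By \eqref{domains}, Step 1 solves the problem without stars when $j=0$. Boundedness of the third component of $\LL_0(\la)$ follows from \eqref{trace} applied to $\nabla\bar h$.

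To remove a general $j$, use geodesic coordinates on $\Sigma$ near $\Gamma$, with $r$ the distance to $\Gamma$. Put $\mathsf m=\br\la+(-\Delta_\Gamma)^{1/2}$ and $h^j=\sigma^{-1}\chi(r)\mathsf m^{-1}e^{-r\mathsf m}j$, where $\chi$ is a cutoff equal to $1$ near $0$. Then $\sigma\p_\nu h^j=j$. Also $\nm{h^j}_s\ls\nm{\mathsf m^{s-3/2}j}_0$ for $s=0,1,2$, and hence for $0\le s\le2$. Therefore
\[
\nm{h^j}_{3/2+\ep}+\br\la\nm{h^j}_{1/2+\ep}\ls\nm{\mathsf m^\ep j}_0 .
\]
We subtract the mean of $h^j$ and apply Step 1 to the remainder.

\emph{Step 3: Tangential regularity.} The flows $\phi_\tau$ preserve $\Omega$, $\Sigma$, $\Sigma_s$ and $\Gamma$. After a change of variables, $\phi_{-\tau}^*\LL_0(\la)\phi_\tau^*-\LL_0(\la)$ consists of terms of the kinds just estimated, with smooth coefficients of size $O(\tau)$. Its norm between the spaces without stars is thus $O(\tau)$, uniformly in $\la$. Lemma \ref{commute} completes the proof.
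\end{proof}

Write $\LL_0$ for the operator obtained by replacing $\la$ with $\dt$. By Plancherel's theorem it is an isomorphism from $e^t\XX$ to $e^t\YY$. The function $\LL_0(\la)^{-1}$ is holomorphic and polynomially bounded on $\Re\la\ge1$, so the inverse is causal by the Paley--Wiener theorem. Consequently there is $C_0$ such that
\begin{equation}\label{C0}
\LL_0:{}_0\XX(-1,T)\to{}_0\YY(-1,T)\ \text{ is invertible and }\ \nm{\LL_0^{-1}}\le C_0\qquad(0<T\le1).
\end{equation}

\subsection{The spectrum at an equilibrium}

Let $\LL(\la):\mathcal X_\la\to\mathcal Y_\la$ be given by \eqref{L} with $\la$ in place of $\dt$. We call $\la$ \emph{singular} if this map is not invertible.

\begin{lemma}\label{spectrum}
In $\Re\la\ge-1$ the operator $\LL(\la)$ is Fredholm of index zero, there are finitely many singular points, and $\LL(\la)^{-1}$ is meromorphic and uniformly bounded for large $|\la|$. Moreover:
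\begin{enumerate}
\item If the equilibrium is normally stable, the only possible singular point in $\Re\la\ge0$ is $0$. It is a simple pole, and $\ker\LL(0)=\{0\}\times\mathcal J$.
\item If $Q$ has a negative direction, there is a singular point $\la_*>0$. It has a real null vector $(\hat\bv,\hat\by)$ with $Q(\hat\by,\hat\by)<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The difference $\LL(\la)-\LL_0(\la+2)$ is a fixed operator, bounded on $\VV^0_*\times\HH_*^{1/2+\ep}$. As a map $\mathcal X_\la\to\mathcal Y_\la$ it is compact and has norm $O(\br\la^{\ep-1})$. The first assertions follow from Theorem \ref{gain} and the analytic Fredholm theorem. If $\LL(\la)\bz=0$, then testing with $\bv$ and using \eqref{green} gives
\begin{equation}\label{eigen}
\la\MM(\bv,\bv)+\DD(\bv,\bv)+\bar\la\,Q(\by,\by)=0 .
\end{equation}

(1) If $\Re\la\ge0$ and $Q\ge0$, then \eqref{eigen} forces $\bv=0$. For $\la\ne0$ we then have $\by=\gamma\bv/\la=0$. For $\la=0$, testing with $R\by'$ gives $Q(\by,\by')=0$ for all $\by'\in\HH^1$, so $\by\in\mathcal J$. Conversely, differentiating $\NN(0,\by_a)=0$ shows that $\{0\}\times\mathcal J\subset\ker\LL(0)$.

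If the pole had order at least two, the two leading Laurent coefficients would provide $0\ne\by_0\in\mathcal J$ and $\bz_1$ with $\LL(0)\bz_1+\LL'(0)(0,\by_0)=0$. This means that $\gamma\bv_1=\by_0$, $\mathsf Ch_1=0$ and $\DD\bv_1+\gamma^*\mathsf K\by_1=0$. Testing with $\bv_1$ gives $\DD(\bv_1,\bv_1)=-Q(\by_1,\by_0)=0$. So $\by_0=0$, a contradiction.

(2) We use the variational device of \cite{GT10}. For $\la>0$ consider, on the space \eqref{W}, the form
\[
\mathsf b_\la(\bv,\bw)=\la^2\MM(\bv,\bw)+\la\DD(\bv,\bw)+Q(\gamma\bv,\gamma\bw).
\]
We have $Q(\by,\by)\ge\frac\sigma2\nm{\nabla h}_0^2-C\nm\by_0^2$, and $\gamma:\VV^1\to\HH^0$ is compact. Hence $\mathsf b_\la+C_\la\MM$ is coercive on $\mathcal W$, and the minimum $\iota(\la)$ of $\mathsf b_\la(\bw,\bw)$ subject to $\MM(\bw,\bw)=1$ is attained.

The function $\iota(\la)-\la^2$ is concave and nondecreasing. So $\iota$ is continuous and is positive for large $\la$. Testing with $R\by$, where $Q(\by,\by)<0$, shows that it is negative for small $\la$. Choose $\la_*$ with $\iota(\la_*)=0$, and let $\bw$ be a minimizer. Then $\mathsf b_{\la_*}(\cdot,\bw)=0$.

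Since $\bw\in\VV^1$, we have $(\MM\bw,0,0)\in\mathcal Y_{\la_*}$. If this were equal to $\LL(\la_*)\bz$, then $\bv\in\mathcal W$, and testing with $\bw$ would give $\la_*=\mathsf b_{\la_*}(\bv,\bw)=0$. Hence $\la_*$ is singular. The sign of $Q(\hat\by,\hat\by)$ follows from \eqref{eigen}.
\end{proof}

Fix a smooth function $\chi_+$ that equals $0$ for $t\le0$ and $1$ for $t\ge1$.

\begin{theorem}\label{lindecay}
If the equilibrium is normally stable, then for small $\omega>0$ the map
\[
\mathcal J\times e^{-\omega t}{}_0\XX\to e^{-\omega t}{}_0\YY,\qquad(\by_\infty,\tilde\bz)\mapsto\LL\big(\chi_+(0,\by_\infty)+\tilde\bz\big)
\]
is an isomorphism.
\end{theorem}

\begin{proof}
Choose $\omega\in(0,1)$ so that $0$ is the only singular point in $\Re\la\ge-\omega$. Let $\mathbf f\in e^{-\omega t}{}_0\YY$, with Laplace transform $\hat{\mathbf f}$. Inverting $\LL(\la)$ on the line $\Re\la=1$ gives the unique solution $\bz\in e^t\XX$ of $\LL\bz=\mathbf f$, and it vanishes for $t<0$. This uniqueness proves injectivity.

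Inverting on $\Re\la=-\omega$ gives a second solution $\bz'\in e^{-\omega t}\XX$. By the residue theorem, first for $\mathbf f$ smooth with compact support and then by density, $\bz-\bz'=\mathsf P\hat{\mathbf f}(0)$. Here $\mathsf P$ is the residue of $\LL(\la)^{-1}$ at $0$, and its range lies in $\ker\LL(0)$. Thus $\bz-\bz'=(0,\by_\infty)$ with $\by_\infty\in\mathcal J$. The function $\bz-\chi_+(0,\by_\infty)$ vanishes for $t<0$ and equals $\bz'$ for $t>1$, so it belongs to $e^{-\omega t}{}_0\XX$.
\end{proof}

\section{Nonlinear estimates}\label{sec:nl}

In this section a map is called \emph{smooth} if it is $C^\infty$ and each of its derivatives is bounded on bounded sets. Time intervals lie in $(-2,2)$ and have length at least $1$. The facts (T1)--(T4) about Sobolev spaces in time are listed in Appendix \ref{app:time}.

\subsection{Estimates at a fixed time}

Expanding the time derivatives in \eqref{F}, we write
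\[
\FF(\bz)=\mathcal M(t,\by)\dt\bv+\FF_0(t,\bz,\dt\by)+\FF_1(t,\bz).
\]
The first two terms make up the first line of \eqref{F}, and $\FF_1$ is the rest.

\begin{lemma}\label{static}
Let $\alpha\in\{\ep,2\ep\}$. As functions of $t$, $\bz\in\VV^{1+\alpha}_*\times\HH^{3/2+\alpha}_*$ and $\dt\by\in\HH^{1/2+\alpha}_*$, the maps $\mathcal M$, $\FF_0$ and $\FF_1$ are smooth. Their values lie in the bounded operators on $\VV^0_*$, in $\VV^0_*$, and in $\VV^{-1+\alpha}_*$, respectively. At $t=0$ and $\bz=\bz^\circ$ we have $\mathcal M=\MM$ and
\begin{equation}\label{DF1}
D\FF_1\,\tilde\bz=\DD\tilde\bv+\sigma\gamma^*(-\Delta\tilde h,\tilde q)+\mathsf R\tilde\by,\qquad\nm{\mathsf R\tilde\by}_{-1+\ep,*}\ls\nm{\tilde\by}_{3/2+\ep/2,*}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{extension}, $\bar h$, $\nabla\bar h$ and $\dt\bar h$ lie in $H^{1+\alpha}_*$, and $\dt\nabla\bar h\in H^\alpha_*$. Every coefficient in \eqref{F} has the form $G(t,x,q,\bar h,\nabla\bar h)$ with $G\in C^\infty$. By Lemma \ref{products}, such a coefficient is a smooth function of $(t,\by)$ with values in $H^{1+\alpha}_*$, and it multiplies $H^s_*$ for $|s|\le1+\alpha$. In particular $U\in H^{1+\alpha}_*$. The test field is $\Xi=G_1w+G_2b$ with coefficients of this kind. So a functional of $\Xi$ in $L^2_*$ or $H^{-1+\alpha}_*$ defines a functional of $\bw$ in $\VV^0_*$ or $\VV^{-1+\alpha}_*$, respectively. We now go through the terms.

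\emph{Inertia.} The factors of $\dt v$ and $\dt c$ are multipliers of $L^2_*$. Each remaining term in the fluid inertia is a product of elements of $H^{1+\alpha}_*$ and at most one of $\nabla U,\dt\nabla\bar h\in H^\alpha_*$. It therefore lies in $H^\alpha_*\subset L^2_*$. The inertia of the body involves only finite-dimensional quantities.

\emph{Viscosity and friction.} The viscous term is $\int\mathsf T:\nabla\Xi$ with $\mathsf T=\mu J(\dm_FU)F^{-T}\in H^\alpha_*$. It lies in $H^{-1+\alpha}_*$ because $\nabla:H^{1-\alpha}\to H^{-\alpha}$. The friction term is the pairing in $L^2(\Sigma_s)$ of the trace of an $H^{1+\alpha}_*$ function with the trace of $w$.

\emph{Potential energy.} The quantities $E_h$, $E_\xi$ and $E_q$ are traces of coefficients $G$, so they lie in $H^{1/2+\alpha}_*(\Sigma)$. Hence $\dv_\Sigma E_\xi\in H^{-1/2+\alpha}_*(\Sigma)$, which pairs with $w\cdot n\in H^{1/2-\alpha}(\Sigma)$. Here it matters that $\alpha>0$: test functions in $H^{1/2-\alpha}$ have no trace on $\Gamma$, and no boundary term arises.

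In each case the linear operations preserve the stars by Lemma \ref{commute}.

It remains to prove \eqref{DF1}. The derivative in $\bv$ is $\DD$, and $E_{\xi\xi}=\sigma I$ gives the Laplacian. The other terms coming from the potential energy contain at most one derivative of $\tilde h$. At $v=0$ the field $U$ depends on $\bar h$ but not on $\nabla\bar h$. So in the viscous and friction terms the variation of $\nabla\bar h$ occurs only as a multiplier of $H^s_*$ with $|s|\le1$. For that purpose its $H^{1+\ep/2}_*$ norm suffices.
\end{proof}

\subsection{Estimates in time}

Let $\AA_0=H^\kappa H^{1+\ep}_*(\Omega)$ and $\AA=\AA_0\cap H^{1+\kappa}H^\ep_*(\Omega)$. By Lemma \ref{products}, (T1) and the product rule in $t$, both are algebras. Inequality \eqref{trace}, the Fourier transform in $t$ and H\"older's inequality give
\begin{equation}\label{G}
\nm{a|_\Gamma}_{\mathbb G}\ls\nm a_{\AA_0}^{1-\ep}\nm a_\AA^\ep .
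\end{equation}

\begin{lemma}\label{smooth}
The map $\NN:\XX(I)\to\YY(I)$ is smooth, with bounds uniform in $I$. There is a bounded linear map $\bz_0\mapsto\bz^\flat$ from $\ZZ$ to $\XX$ such that $\bz^\flat$ is supported in $|t|<1$, $\bz^\flat(0)=\bz_0$ and $\dt\by^\flat(0)=\gamma\bv_0$. For compatible data,
\[
\mathcal R(\bz_0):=1_{t>0}\,\NN(\bz^\flat)\in{}_0\YY(-1,2),
\]
and $\mathcal R$ is Lipschitz on bounded sets of such data.
\end{lemma}

\begin{proof}
\emph{Step 1: Smoothness.} By Lemma \ref{static} and (T2), the terms $\FF_0$ and $\FF_1$ are smooth into $H^\kappa\VV^0_*$ and $H^\kappa\VV^{-1+\ep}_*$. By (T1), $\mathcal M\dt\bv$ is smooth into $H^\ep\VV^0_*$. The second component of $\NN$ is linear and bounded. The third is the trace of some $G(t,x,\bar h,\nabla\bar h)$. This function is smooth into $\AA_0$ by (T2), and then into $\AA$ by the chain rule in $t$. Now apply \eqref{G}.

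\emph{Step 2: Lifting the data.} Let $\chi\in C_c^\infty(-1,1)$ equal $1$ near $0$, and let $\pi_0$ subtract the mean on $\Sigma$. With $\mathsf S_t$ from Lemma \ref{extension}, put
\[
\bv^\flat=\chi\bv_0,\qquad h^\flat=\chi\big(h_0+t\,\pi_0\mathsf S_t(v_0\cdot n)\big),\qquad q^\flat=\chi(q_0+tc_0).
\]
Since $v_0\cdot n\in H_*^{1/2+2\ep}$, that lemma with $a=\kappa$ and $a=1+\kappa$ gives $\bz^\flat\in\XX$.

\emph{Step 3: Truncating the residual.} The second and third components of $\NN(\bz^\flat)$ vanish at $t=0$, so (T3) applies to them. It also applies to the inertia terms, which lie in $H^\ep\VV^0_*$, and to $\FF_1(t,\bz^\flat)-\chi f$, where $f=\FF_1(0,\bz_0)$.

This leaves $1_{t>0}\chi f$. By Lemma \ref{static}, $f\in\VV^{-1+2\ep}_*$. The Fourier transform of $1_{t>0}\chi$ is $O(\br\tau^{-1})$, and for $a\ge1$,
\[
\int_\R\br\tau^{2\kappa-2}(a+\br\tau)^{-1+\ep}\,d\tau\ls a^{-1+2\ep}.
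\]
The spectral theorem for $A$, applied to $f$ and to its tangential derivatives, now gives $\nm{(1_{t>0}\chi f,0,0)}_\YY\ls\nm f_{-1+2\ep,*}$. The Lipschitz bound follows by applying the same linear estimates to differences.
\end{proof}

\subsection{Estimates on short intervals}

\begin{lemma}\label{freeze}
There is $\delta_*>0$ with the following property. Suppose that $\bz\in\XX$ and
\begin{equation}\label{near}
|t_0|+\nm{\bz(t_0)-\bz^\circ}_{\VV^{1+\ep}_*\times\HH^{3/2+\ep}_*}\le\delta_* .
\end{equation}
Then for all small $T$ and all $\tilde\bz\in\XX$ that vanish for $t<t_0$,
\[
\nm{(D\NN(\bz)-\LL_0)\tilde\bz}_{\YY(I)}\le\frac1{4C_0}\nm{\tilde\bz}_{\XX(I)},\qquad I=(t_0-1,t_0+T).
\]
If $u^\circ=0$, the term $|t_0|$ may be dropped from \eqref{near}.
\end{lemma}

\begin{proof}
Normalize $\nm{\tilde\bz}_{\XX(I)}=1$. We write $o(1)$ for quantities that tend to zero with $T$, uniformly in $\tilde\bz$. By (T4), $\tilde\by$ is $o(1)$ in $H^\kappa\HH^{1/2+\ep}_*$. By interpolation it is also $o(1)$ in $H^\kappa\HH^{3/2+\ep/2}_*$.

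The term $D\FF_0\,\tilde\bz$ is bounded in $H^\kappa\VV^0_*$, so it is $o(1)$ in $H^\ep\VV_*^0$ by (T4). In the term $(D\mathcal M\,\tilde\by)\dt\bv$ we may replace $\dt\bv$ by $1_{t>t_0}\dt\bv$, which is $o(1)$ in $H^\ep\VV^0_*$.

The other terms of $D\FF\,\tilde\bz$ are $\mathcal M\dt\tilde\bv$ and $D\FF_1\tilde\bz$. Their operator coefficients are $H^\kappa$ functions of $t$. By (T1), (T3) and (T4), replacing these coefficients by their values at $t_0$ costs $o(1)$. By Lemma \ref{static}, replacing them next by their values at $(0,\bz^\circ)$ costs $O(\delta_*)$, with a constant independent of $\bz$. What remains is the first component of $\LL_0\tilde\bz$ and the term $\mathsf R\tilde\by$, which is $o(1)$.

The second components agree. The third component of $D\NN(\bz)\tilde\bz$ is the trace of $G_1\cdot\nabla\bar{\tilde h}+G_2\bar{\tilde h}$, with $G_1,G_2\in\AA$. The terms $(G_1-G_1(t_0))\cdot\nabla\bar{\tilde h}$ and $G_2\bar{\tilde h}$ are bounded in $\AA$ and are $o(1)$ in $\AA_0$. By \eqref{G} they are $o(1)$ in $\mathbb G$. Finally, the trace of $G_1(t_0)\cdot\nabla\bar{\tilde h}$ differs from $\sigma\p_\nu\tilde h$ by $O(\delta_*)$ in $\mathbb G$.

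We first choose $\delta_*$ small and then $T$ small. If $u^\circ=0$, the system is autonomous.
\end{proof}

\section{Well-posedness, decay and instability}\label{sec:wp}

\begin{proof}[Proof of Theorem \ref{local}]
\emph{Step 1: Existence.} If $\tilde\bz\in{}_0\XX(-1,T)$ solves
\[
\mathcal G(\tilde\bz):=\NN(\bz^\flat+\tilde\bz)-\NN(\bz^\flat)+\mathcal R(\bz_0)=0,
\]
then $\bz=\bz^\flat+\tilde\bz$ solves \eqref{system} on $(0,T)$ with initial value $\bz_0$. Consider the map $\tilde\bz\mapsto\tilde\bz-\LL_0^{-1}\mathcal G(\tilde\bz)$ on the ball of radius $r$ in ${}_0\XX(-1,T)$. For small $T$, Lemmas \ref{smooth} and \ref{freeze} and \eqref{C0} bound its Lipschitz constant by $\frac14+C(r+\delta)$. Its value at $0$ has norm at most
\[
C_0\nm{\mathcal R(\bz^\circ)}_{\YY(-1,T)}+C\delta,
\]
and the first term tends to zero with $T$ by (T4). Choose $r$ small, and then $T$ and $\delta$ small. The map is then a contraction of the ball, and it is Lipschitz in $\bz_0$. We may also arrange that the resulting solution satisfies \eqref{near} and $|q|+\nm{\bar h}_{C^1}\le r_0$ throughout $[0,T]$.

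\emph{Step 2: Uniqueness.} Let $\bz'$ be another solution with the same data. The kinematic equation gives $\dt\by'(0)=\dt\by(0)$. So by (T3), the difference $\tilde\bz=\bz'-\bz$, extended by zero to $t<0$, lies in $\XX$, and $\NN(\bz+\tilde\bz)=\NN(\bz)$ for $t<T$.

Let $t_0$ be the largest time up to which $\tilde\bz$ vanishes, and suppose that $t_0<T$. On $I=(t_0-1,t_0+\tau)$ with $\tau$ small, Taylor's formula, Lemma \ref{freeze} and \eqref{C0} give
\[
\nm{\tilde\bz}_{\XX(I)}\le\tfrac14\nm{\tilde\bz}_{\XX(I)}+C\nm{\tilde\bz}_{\XX(I)}^2 .
\]
By (T4) this norm tends to zero with $\tau$. Hence it vanishes for small $\tau$, which contradicts the choice of $t_0$.
\end{proof}

For long times we use the equivalence
\begin{equation}\label{localize}
\nm{e^{\omega t}\bz}_\XX^2\approx\sum_{i=-\infty}^\infty e^{2\omega i}\nm\bz^2_{\XX(i-1,i+1)},
\end{equation}
and the same for $\YY$. It follows from a partition of unity in $t$, since in the spectral representation of $A$ these are scalar Sobolev norms with uniformly temperate weights. When $u^\circ=0$, the map $\NN$ is local in time and commutes with time translations. So the bounds of Lemma \ref{smooth} hold uniformly on the intervals $(i-1,i+1)$.

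\begin{proof}[Proof of Theorem \ref{stable}]
Put $\bz_a=(0,\by_a)$, so that $\NN(\bz_a)=0$. Take $\omega$ from Theorem \ref{lindecay}. For $\tilde\bz\in e^{-\omega t}{}_0\XX$ define
\[
\mathcal G(a,\tilde\bz)=\NN(\bz^\flat+\chi_+\bz_a+\tilde\bz)-\NN(\bz^\flat)+\mathcal R(\bz_0).
\]
This vanishes for $t<0$, and it equals $\NN(\bz_a+\tilde\bz)-\NN(\bz_a)$ for $t>1$. By Lemma \ref{smooth} and \eqref{localize}, $\mathcal G$ is a $C^1$ map into $e^{-\omega t}{}_0\YY$. Its derivative differs from the map
\[
(a',\tilde\bz')\mapsto\LL\big(\chi_+\p_a\bz_a|_{a=0}\,a'+\tilde\bz'\big)
\]
by $O(\nm{\bz_0}_\ZZ+|a|+\nm{e^{\omega t}\tilde\bz}_\XX)$. For the derivative in $a$ we use here that $D\NN(\bz_a)\p_a\bz_a=0$. The displayed map is an isomorphism by Theorem \ref{lindecay}.

Since $\mathcal G(0,0)=\mathcal R(\bz_0)=O(\nm{\bz_0}_\ZZ)$, the contraction principle gives a zero of $\mathcal G$ with $|a|+\nm{e^{\omega t}\tilde\bz}_\XX\ls\nm{\bz_0}_\ZZ$. Then $\bz^\flat+\chi_+\bz_a+\tilde\bz$ is the required solution. The pointwise decay holds because $\kappa>1/2$. The solution satisfies \eqref{near}, with $\bz^\circ=0$ and without $|t_0|$, at all times. So the uniqueness argument above applies.
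\end{proof}

\begin{proof}[Proof of Theorem \ref{unstable}]
Since $2\ep\le\ep_0$, we may use all the preceding results with $2\ep$ in place of $\ep$, and we do so in this proof. The space $\XX$ then embeds in $C_b(\R;\ZZ)$, where $\ZZ$ is the original space of data.

Take $\la_*$ and $(\hat\bv,\hat\by)$ from Lemma \ref{spectrum}, and put $\bz^1=e^{\la_*t}(\hat\bv,\hat\by)$. Choose $\omega\in(\la_*,2\la_*)$ such that the line $\Re\la=\omega$ contains no singular point. Then $\LL:e^{\omega t}\XX\to e^{\omega t}\YY$ is an isomorphism. By extension and restriction we obtain a bounded right inverse $\LL^{-1}$ on $(-\infty,0)$. We solve
\[
\tilde\bz=-\LL^{-1}(\NN-\LL)(\delta\bz^1+\tilde\bz)\qquad\text{in }e^{\omega t}\XX(-\infty,0).
\]
On each interval $(i-1,i+1)$ with $i\le-1$, the map $\NN-\LL$ vanishes to second order at $0$. Also $2\la_*>\omega$. By \eqref{localize}, for small $\delta>0$ the right side is therefore a contraction on a ball of radius $C\delta^2$.

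The function $\bz=\delta\bz^1+\tilde\bz$ is a solution, and $\nm{\bz(t)}_\ZZ\ls e^{\la_*t}$. Moreover $\by(0)=\delta\hat\by+O(\delta^2)$ in $C^1$. Hence
\[
\en(\by(0))=\en(0)+\tfrac12\delta^2Q(\hat\by,\hat\by)+O(\delta^3)<\en(0)
\]
for small $\delta$.
\end{proof}

\section{The metacenter}\label{sec:meta}

In this section the reference configuration is the hydrostatic equilibrium, $u^\circ=0$, and heights are measured from the surface. This changes $\en$ only by a constant and a multiple of the liquid volume. The description of a configuration by $(h,q)$ requires only that $\nm h_\infty+|q|$ be small, and puts no restriction on the slope. The sign and the null space of the second variation at an equilibrium do not depend on the coordinates, so we may compute them in these.

We order the $W_k$ so that the first $m-d$ generate horizontal rigid motions of the body. Let $\HH^1_\perp$ be the subspace of $\HH^1$ on which the first $m-d$ components of $q$ vanish.

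\subsection{The hydrostatic second variation}

To $\by=(h,q)$ we associate the elevation $\eta=h+Wq\cdot e_d$ on $\Sigma$, and the vertical displacement
\[
Wq\cdot e_d=\ell(x')=\ell_0+\alpha\cdot(x'-x'_\Pi)\quad\text{on }\Pi .
\]
The field $Wq$ has zero flux through the plane $\{x_d=0\}$. So the volume constraint reads $\int_\Sigma\eta+|\Pi|\ell_0=0$.

\begin{lemma}\label{hydro}
We have $D\en_g(0)=0$, and $Q_g=D^2\en_g(0)$ is given by
\[
g^{-1}Q_g(\by,\by)=\int_\Sigma\eta^2+|\Pi|\ell_0^2+\int_\Pi\big(\alpha\cdot(x'-x'_\Pi)\big)^2-|B^-|\,|\alpha|^2\,(x_G-x_B)\cdot e_d .
\]
If $GM>0$, then $Q_g(\by,\by)\ge c\nm\by_0^2$ on $\HH^1_\perp$ for some $c>0$. If $GM<0$, then $Q_g$ has a negative direction in $\HH^1$.
\end{lemma}

\begin{proof}
Extend a smooth $\eta$ across $\Pi$. Let the surface be the part of the graph of $\tau\eta$ outside the body, and move the body by $\Psi_{\tau q}$. On $B$ the function $z_\tau=e_d\cdot\Psi_{\tau q}$ is affine. Up to a constant and an error $O(\tau^3)$,
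\[
g^{-1}\en_g=\frac{\tau^2}2\int_\Sigma\eta^2-\int_B\min(z_\tau,0)+|B^-|z_\tau(x_G).
\]
Accounting for the thin region between the planes $\{z_\tau=0\}$ and $\{x_d=0\}$, we find
\[
-\int_B\min(z_\tau,0)=-|B^-|z_\tau(x_B)+\frac{\tau^2}2\int_\Pi\ell^2+O(\tau^3).
\]
Since $x_G-x_B$ is vertical,
\[
z_\tau(x_G)-z_\tau(x_B)=\big(1-\tfrac12\tau^2|\alpha|^2\big)(x_G-x_B)\cdot e_d+O(\tau^3).
\]
There is no linear term, so the quadratic term is the Hessian. On $\HH^1_\perp$ the triple $(\eta,\ell_0,\alpha)$ determines $\by$, which gives the lower bound. If $GM<0$, take $\eta=0$, $\ell_0=0$, and $\alpha$ minimizing in \eqref{GM}.
\end{proof}

\subsection{Construction of the meniscus}

\begin{lemma}\label{meniscus}
Under the hypotheses of Theorem \ref{meta}, for small $\sigma$ there is an equilibrium $\by_\sigma=(h_\sigma,q_\sigma)$ with $\int_\Sigma h_\sigma=0$. It satisfies $\nm{\nabla h_\sigma}_\infty\le C$, and $\nm{h_\sigma}_\infty+|q_\sigma|\to0$ as $\sigma\to0$. If $d=3$, then $\by_\sigma=0$.
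\end{lemma}

\begin{proof}
If $d=3$, then $H=0$, Young's law holds, and $\int_\Gamma\nu\cdot\rs=-\int_\Pi\dv_\Pi\rs=0$ for every rigid field $\rs$. So $0$ is critical for $\en_c$ by \eqref{variation}, and it is critical for $\en_g$ by Lemma \ref{hydro}. Now let $d=2$, and put $\delta=(\sigma/g)^{1/2}$.

\emph{Step 1: The equations.} Parametrize the unknown surface by arclength $s\in[0,l]$, from the right side of the body to the left side of its next periodic copy. Let $\psi(s)$ be its inclination. Let $\bp\in\R^6$ list the following quantities: the heave and heel of the body, the positions of the two contact points on the hull, the length $l$, and the level $z$ at which the hydrostatic pressure vanishes. Let $\bp_0$ be their hydrostatic values.

Let $\vartheta_0,\vartheta_1\in(0,\pi)$ be the angles, measured through the liquid, between the hull and the horizontal at the two contact points. Young's law prescribes
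\[
\psi(0)=\psi_0(\bp):=\theta-\vartheta_0,\qquad\psi(l)=\psi_1(\bp):=\vartheta_1-\theta .
\]
For $\bp$ near $\bp_0$ we have $|\psi_i|\le\psi_*$, for some constant $\psi_*<\pi$.

The Young--Laplace equation is $\delta^2\psi'=x_2-z$. It is equivalent to $\delta^2\psi''=\sin\psi$ together with its validity at $s=0$. To the latter condition we add five more: the curve ends at the second contact point (two equations), the liquid has the given volume, and the vertical force and the torque on the body vanish. We write these six equations as $\mathsf F_\delta(\psi,\bp)=0$. The horizontal force then vanishes as well, because $\en$ is invariant under horizontal translations.

Setting $\psi=0$ and $\delta=0$ gives the hydrostatic system $\mathsf F_0(\bp)=0$, which is solved by $\bp_0$. Its Jacobian there is invertible. Indeed, by transversality the first four equations determine the contact points, $l$ and $z$ in terms of heave and heel. The last two then become, up to an invertible factor, the gradient of $\en_g$ on configurations with a flat surface and the given volume. By Lemma \ref{hydro} the Hessian of that function is
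\[
g\big(|\Pi|+|\Pi|^2/|\Sigma|\big)\ell_0^2+g|B^-|\,GM\,\alpha^2,
\]
which is nondegenerate.

\emph{Step 2: A fixed point.} Given $\bp$ and a continuous $\psi$ with $|\psi|\le\psi_*$, solve the linear problem
\[
\delta^2\tilde\psi''=\frac{\sin\psi}{\psi}\,\tilde\psi,\qquad\tilde\psi(0)=\psi_0(\bp),\quad\tilde\psi(l)=\psi_1(\bp).
\]
The coefficient lies in $[c_*^2,1]$, where $c_*^2=\sin\psi_*/\psi_*>0$. By the maximum principle $\tilde\psi=\psi_0w_0+\psi_1w_1$, with
\begin{equation}\label{layers}
0\le w_0\le e^{-c_*s/\delta},\qquad0\le w_1\le e^{-c_*(l-s)/\delta},\qquad w_0+w_1\le1 .
\end{equation}
Hence $|\tilde\psi|\le\psi_*$, $\nm{\tilde\psi}_{L^1}\ls\delta$ and $\delta^2|\tilde\psi'|\ls\delta$. It follows that $\mathsf F_\delta(\tilde\psi,\bp)=\mathsf F_0(\bp)+O(\delta)$ uniformly.

Rescale arclength to $[0,1]$, and consider the continuous compact map
\[
(\psi,\bp)\mapsto\big(\tilde\psi,\ \bp-D\mathsf F_0(\bp_0)^{-1}\mathsf F_\delta(\tilde\psi,\bp)\big).
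\]
For $r$ small and then $\delta$ small, it maps $\{|\psi|\le\psi_*\}\times\{|\bp-\bp_0|\le r\}$ into itself. Schauder's theorem gives a fixed point, and it satisfies $|\bp-\bp_0|\ls\delta$.

\emph{Step 3: The slope.} By \eqref{layers}, $\psi\to0$ uniformly outside distance $\sqrt\delta$ from the endpoints. Within that distance of the $i$-th endpoint, the unoriented angle between the curve and the hull direction lies between $\theta$ and $\vartheta_i$, up to $o(1)$. Both of these lie in $(0,\pi)$, and $X$ is tangent to the hull. So the curve is uniformly transversal to the collar lines, and it lies within $O(\delta)$ of $\Sigma$. It is therefore a graph $h_\sigma$ with the stated bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{meta}]
The second variation at $\by_\sigma$ is
\[
Q=D^2\en_g(\by_\sigma)+\sigma D^2\en_c(\by_\sigma).
\]
The functional $\en_g$ contains no derivatives of $h$. So $D^2\en_g(\by_\sigma)\to Q_g$ in the norm of forms on $\HH^0$. The area element is strictly convex in $\xi$, and $\nabla h_\sigma$ is bounded. Together with the trace inequality, this gives
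\[
c\nm{\nabla h}_0^2-C\nm\by_0^2\le D^2\en_c(\by_\sigma)(\by,\by)\le C\nm\by_1^2
\]
with constants independent of $\sigma$.

If $GM<0$, the negative direction from Lemma \ref{hydro} remains negative for $Q$ when $\sigma$ is small. If $GM>0$, the same lemma shows that $Q$ is positive definite on $\HH^1_\perp$ when $\sigma$ is small.

It remains to treat the horizontal directions. For $d=2$ we translate the whole configuration. For $d=3$ we translate the body and rotate it about the vertical, keeping the surface flat. In both cases we obtain a smooth $(m-d)$-parameter family of equilibria with the same liquid volume. Its tangent space consists of null vectors of $Q$ and is a complement of $\HH^1_\perp$. So when $GM>0$ we have $Q\ge0$, and $\mathcal J$ is exactly this tangent space. Neither $\mu$ nor $\beta$ enters $Q$.
\end{proof}

\appendix
\section{Analysis tools}

\subsection{Tangential regularity and products}

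\begin{lemma}\label{commute}
Let $\mathsf T:\mathcal H\to\mathcal H'$ be bounded, and suppose that $\nm{\phi_\tau^*\mathsf T-\mathsf T\phi^*_\tau}\le C|\tau|$ for each of the flows and all $|\tau|\le1$. Then $\mathsf T:\mathcal H_*\to\mathcal H'_*$ is bounded. If $\mathsf T$ is invertible, the same holds for $\mathsf T^{-1}$. The bounds depend only on $C$ and the norms of these operators and of the flows.
\end{lemma}

\begin{proof}
In a Hilbert space, $f$ lies in the domain of the generator if and only if $\nm{\phi_\tau^*f-f}=O(\tau)$. This proves the first claim. For the second, note that $\phi_\tau^*\mathsf T^{-1}-\mathsf T^{-1}\phi_\tau^*=\mathsf T^{-1}(\mathsf T\phi_\tau^*-\phi_\tau^*\mathsf T)\mathsf T^{-1}$.
\end{proof}

By the chain rule, the hypothesis holds for derivatives, multiplication by smooth functions, traces on $\Sigma$, $\Sigma_s$ and $\Gamma$, and their adjoints. The lemma also shows that changing the action by $O(\tau)$ does not change $\mathcal H_*$. So the Piola, density and dual actions define the same starred spaces as composition does.

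\begin{lemma}\label{products}
Let $0<\alpha<1/2$ and $|s|\le1+\alpha$. Then $H^{1+\alpha}_*(\Omega)\subset C^0(\overline\Omega)$, and
\begin{equation}\label{prod}
\nm{ab}_s\ls\min\big(\nm a_{1+\alpha,*}\nm b_s,\ \nm a_{1+\alpha}\nm b_{s,*}\big),\qquad\nm{ab}_{s,*}\ls\nm a_{1+\alpha,*}\nm b_{s,*}.
\end{equation}
For $G\in C^\infty(\overline\Omega\times\R^k)$, the map $a\mapsto G(\cdot,a)$ is smooth on $H^{1+\alpha}_*$, with derivatives bounded on bounded sets. Finally,
\begin{equation}\label{trace}
\nm a_{H^\alpha(\Gamma)}\ls\nm a_{1+\alpha},\qquad\nm a_{L^2(\Gamma)}\ls\nm a_{1+\alpha}^{1-\alpha}\nm a_\alpha^\alpha .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: A trilinear estimate.} Let $|s_i|<3/2$, $s_1+s_2+s_3>1$, and $s_i+s_j\ge0$ for $i\neq j$. We claim that $|\int a_1a_2a_3|\ls\prod\nm{a_i}_{s_i}$, provided that any one of the three norms is starred.

Localize to a chart in which $\Omega$ is a whole space, a half-space or a quadrant. If $d=3$, take the $x_3$ direction parallel to the faces. Extend the factors of nonnegative order by even reflection, and a factor of negative order by zero. These extensions are bounded and commute with $\p_3$.

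Decompose the factors into dyadic pieces. If $d=3$, apply the two-dimensional Bernstein inequality on each plane $x_3=\text{const}$, and use
\[
\sup_{x_3}\nm{f(\cdot,x_3)}_{L^2}\ls\nm f_0+\nm{\p_3f}_0
\]
for the starred factor. In either dimension, the pieces at frequencies $N_1,N_2,N_3$ then contribute at most $C\min_iN_i$ times the product of their $L^2$ norms. For the starred factor this norm includes $\p_3$. The contribution vanishes unless the two largest frequencies are comparable. If, say, $N_1\sim N_2\gtrsim N_3$, the sum is bounded by the Cauchy--Schwarz inequality, because
\[
\sup_{N_1}\ N_1^{-s_1-s_2}\sum_{N_3\ls N_1}N_3^{1-s_3}<\infty .
\]
This proves the claim.

The exponents $(1+\alpha,s,-s)$ give the first bound in \eqref{prod}, and the product rule gives the second. The same use of Bernstein's inequality gives the embedding in $C^0$. The first bound in \eqref{trace} is the trace theorem in codimension two. The second follows by summing the bound $\nm{a_N}_{L^2(\Gamma)}\ls N\nm{a_N}_0$ over the dyadic pieces.

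\emph{Step 2: Composition.} Let $a$ range over a bounded subset of $H^{1+\alpha}_*$. For every smooth $G$, the function $G(a)$ is bounded, so it multiplies $L^2$. We have
\[
\nabla(G(a)f)=G(a)\nabla f+G_x(a)f+G_a(a)\nabla a\,f .
\]
The claim with exponents $(\alpha,1,0)$ gives $\nm{\nabla a\,f}_0\ls\nm f_1$. So every $G(a)$ multiplies $H^1$, and by interpolation it multiplies $H^\alpha$. The same formula and the bound $\nm{\nabla a\,f}_\alpha\ls\nm f_{1+\alpha}$ now show that every $G(a)$ multiplies $H^{1+\alpha}$. Taking $f=1$ and $f=Z_ka$ bounds $G(a)$ in $H^{1+\alpha}_*$. Smoothness follows from Taylor's formula and \eqref{prod}.
\end{proof}

\subsection{Extensions}

\begin{lemma}\label{extension}
There are linear operators $\mathsf S_\zeta$ on functions on $\Sigma$, with $\mathsf S_0=I$, that have the following properties.
\begin{enumerate}
\item Let $\chi$ be a cutoff in $(-\zeta_0/2,\zeta_0/2)$ equal to $1$ near $0$, and put $\bar h(p,\zeta)=\chi(\zeta)\mathsf S_\zeta h(p)$. Then $h\mapsto\bar h$ is bounded from $H^s(\Sigma)$ to $H^{s+1/2}(\Omega)$ for $0\le s\le2$.
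\item For $\chi\in C_c^\infty(\R)$, $0\le s\le 2$ and $0\le a\le\min(2,s+3/2)$, the map $h\mapsto t\chi(t)\mathsf S_th$ is bounded from $H^s(\Sigma)$ to $H^a(\R;H^{s+3/2-a}(\Sigma))$.
\end{enumerate}
Both statements also hold with stars.
\end{lemma}

\begin{proof}
Split $h$ by a partition of unity. In a boundary chart $\{(r,y):r>0\}$, extend each piece by $f(-r,y)=3f(r,y)-2f(2r,y)$. This reflection is bounded on $H^s$ for $0\le s\le2$, and it commutes with $\p_y$ and $r\p_r$. In every chart apply $e^{\zeta^2\Delta}$, multiply by a cutoff equal to $1$ on the support of the piece, and sum over the charts.

The bounds without stars follow from Plancherel's theorem and scaling, and they remain true if the Gaussian symbol is multiplied by a polynomial in $\zeta D$. In a boundary chart the tangential fields are generated by $\p_y$, $r\p_r$ and $\zeta\p_\zeta$. In an interior chart they are generated by $\zeta\p_\zeta$ and constant fields. Constant fields commute with $e^{\zeta^2\Delta}$, while
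\[
\zeta\p_\zeta e^{\zeta^2\Delta}=2\zeta^2\Delta e^{\zeta^2\Delta},\qquad r\p_re^{\zeta^2\Delta}=e^{\zeta^2\Delta}r\p_r-2\zeta^2\p_r^2e^{\zeta^2\Delta}.
\]
This gives the bounds with stars.
\end{proof}

\begin{lemma}\label{scale}
Every smooth solenoidal field on $\overline\Omega$ that is tangent to $\Sigma_s$ extends to a smooth solenoidal field on $\overline{\mathcal O}$ that is tangent to $\p\mathcal O$. For $1\le s\le2$, the space $V^s$ contains every solenoidal $H^s$ field tangent to $\Sigma_s$. There is a self-adjoint $A\ge1$ on $\VV^0$ with $D(A^{s/2})=\VV^s$ for $0\le s\le2$.
\end{lemma}

\begin{proof}
In the collar write $v=v'+v_\zeta\p_\zeta$. With $\chi$ as in Lemma \ref{extension}(1) and $\pi_0$ the projection onto mean zero, put
\[
\check v=\chi v+\nabla_\Sigma\Lambda^{-2}\pi_0(\chi'v_\zeta).
\]
This field equals $v$ near $\Sigma$, and we extend it by zero to $\zeta<-\zeta_0$. If $v$ is solenoidal and tangent to $\Sigma_s$, then its flux through each level of $\zeta$ is zero, and so $\check v$ has the same two properties.

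By \cite{Se} there is a sequence $a_k$, $k\geq0$, with $\sum_k|a_k|2^{kj}<\infty$ and $\sum_ka_k(-2^k)^j=1$ for all $j\ge0$. Extend $v$ to $\zeta>0$ by
\[
\mathsf Ev(p,\zeta)=\sum_ka_k\big(-2^k\check v'(p,-2^k\zeta)+\check v_\zeta(p,-2^k\zeta)\,\p_\zeta\big),
\]
and by zero to the rest of $\mathcal O$. Then $\mathsf E:H^j(\Omega)\to H^j(\mathcal O)$ is bounded for every $j\ge0$. It takes solenoidal tangent fields to solenoidal tangent fields.

The Helmholtz projection $\mathbb P$ of the smooth domain $\mathcal O$ is bounded on every $H^j(\mathcal O)$, by regularity for the Neumann problem. Hence $v\mapsto(\mathbb P\mathsf Ev)|_\Omega$ is a bounded projection of $H^s(\Omega)$ onto $V^s$, for all $0\le s\le2$ at once. For $s\ge1$ it fixes every solenoidal tangent field. It follows that $[\VV^0,\VV^2]_{s/2}=\VV^s$. We take for $A$ any self-adjoint operator $\ge1$ on $\VV^0$ with domain $\VV^2$.
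\end{proof}

\subsection{Sobolev spaces in time}\label{app:time}

We record some standard facts. The constants are uniform over intervals of length between $1$ and $4$. For functions with values in a space of operators, $H^\kappa$ is defined by the Slobodeckij norm.

\begin{itemize}
\item[(T1)] A bounded bilinear map induces a bounded map $H^\kappa\times H^s\to H^s$ for $0\le s\le\kappa$, when the second factor and the product take values in Hilbert spaces. This is immediate for $s=0$ and $s=\kappa$, and follows in between by interpolation.

\item[(T2)] A $C^\infty$ map whose derivatives are bounded on bounded sets induces, by composition, a map of the same kind between $H^\kappa$ spaces. This follows from the Slobodeckij norm and Taylor's formula, since $1/2<\kappa<1$.

\item[(T3)] Multiplication by $1_{t>0}$ is bounded on $H^s$ for $0\le s<1/2$. It is bounded on $\{f\in H^s:f(0)=0\}$ for $1/2<s<3/2$. This is Hardy's inequality.

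\item[(T4)] Let $f$ vanish for $t<0$. Its norm on $(-1,T)$, in any of our spaces, tends to $0$ as $T\to0$, because translation is continuous. Moreover, for $0\le s<s'\le2$ we have $\nm f_{H^s(-1,T)}\le o(1)\nm f_{H^{s'}(-1,T)}$ uniformly in $f$. To see this, reflect $f$ about $t=T$ to get an extension supported in $[0,2T]$, and then use Poincar\'e's inequality and interpolation. The same reflection shows that \eqref{G} holds on these intervals with a uniform constant.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{Be} J. T. Beale, Large-time regularity of viscous surface waves, \emph{Arch. Rational Mech. Anal.} 84 (1984).

\bibitem{BL} G. Beck and D. Lannes, Freely floating objects on a fluid governed by the Boussinesq equations, \emph{Ann. Inst. H. Poincar\'e C} 39 (2022).

\bibitem{BF} R. Bhatnagar and R. Finn, Equilibrium configurations of an infinite cylinder in an unbounded fluid, \emph{Phys. Fluids} 18 (2006).

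\bibitem{Boc} E. Bocchi, Floating structures in shallow water: local well-posedness in the axisymmetric case, \emph{SIAM J. Math. Anal.} 52 (2020).

\bibitem{Bou} P. Bouguer, \emph{Trait\'e du navire}, Paris, 1746.

\bibitem{Eu} L. Euler, \emph{Scientia navalis}, St. Petersburg, 1749.

\bibitem{GKLMS} M. V. Gnann, H. Kn\"upfer, K. M. Lam, N. Masmoudi and J. Sauer, Stokes flow in a wedge with a moving contact point: well-posedness with a fixed contact angle and Navier slip, arXiv:2611.22008.

\bibitem{Gr} P. Grisvard, Caract\'erisation de quelques espaces d'interpolation, \emph{Arch. Rational Mech. Anal.} 25 (1967).

\bibitem{GT10} Y. Guo and I. Tice, Linear Rayleigh--Taylor instability for viscous, compressible fluids, \emph{SIAM J. Math. Anal.} 42 (2010).

\bibitem{GT18} Y. Guo and I. Tice, Stability of contact lines in fluids: 2D Stokes flow, \emph{Arch. Ration. Mech. Anal.} 227 (2018).

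\bibitem{GT24} Y. Guo and I. Tice, Stability of contact lines in fluids: 2D Navier--Stokes flow, \emph{J. Eur. Math. Soc.} 26 (2024).

\bibitem{GTWYZ} Y. Guo, I. Tice, L. Wu, X. Yang and Y. Zheng, Global well-posedness of contact lines: 2D Navier--Stokes flow, arXiv:2407.17895.

\bibitem{GTY} Y. Guo, I. Tice and X. Yang, Asymptotic stability of capillary surfaces in three dimensions, arXiv:2611.40143.

\bibitem{IL} T. Iguchi and D. Lannes, Hyperbolic free boundary problems and applications to wave-structure interactions, \emph{Indiana Univ. Math. J.} 70 (2021).

\bibitem{IW} A. Inoue and M. Wakimoto, On existence of solutions of the Navier--Stokes equation in a time dependent domain, \emph{J. Fac. Sci. Univ. Tokyo Sect. IA} 24 (1977).

\bibitem{Jo} F. John, On the motion of floating bodies, I and II, \emph{Comm. Pure Appl. Math.} 2 (1949) and 3 (1950).

\bibitem{La} D. Lannes, On the dynamics of floating structures, \emph{Ann. PDE} 3 (2017).

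\bibitem{MSTT} D. Maity, J. San Mart\'in, T. Takahashi and M. Tucsnak, Analysis of a simplified model of rigid structure floating in a viscous fluid, \emph{J. Nonlinear Sci.} 29 (2019).

\bibitem{Mc} J. McCuan, A variational formula for floating bodies, \emph{Pacific J. Math.} 231 (2007).

\bibitem{PSZ} J. Pr\"uss, G. Simonett and R. Zacher, On convergence of solutions to equilibria for quasilinear parabolic problems, \emph{J. Differential Equations} 246 (2009).

\bibitem{Se} R. T. Seeley, Extension of $C^\infty$ functions defined in a half space, \emph{Proc. Amer. Math. Soc.} 15 (1964).

\bibitem{Sn} I. Ya. \v Sne\u\i berg, Spectral properties of linear operators in interpolation families of Banach spaces, \emph{Mat. Issled.} 9 (1974).

\bibitem{Ta} T. Takahashi, Analysis of strong solutions for the equations modeling the motion of a rigid-fluid system in a bounded domain, \emph{Adv. Differential Equations} 8 (2003).

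\bibitem{TW} I. Tice and L. Wu, Dynamics and stability of sessile drops with contact points, \emph{J. Differential Equations} 272 (2021); arXiv:1907.05731.

\bibitem{Ur} F. Ursell, The decay of the free motion of a floating body, \emph{J. Fluid Mech.} 19 (1964).

\bibitem{Wa} K. Watanabe, Local well-posedness of incompressible viscous fluids in bounded cylinders with $90^\circ$-contact angle, arXiv:2008.05617.

\bibitem{Ya} X. Yang, Global dynamic stability of contact lines in fluids: 2-D droplet problem, arXiv:2602.16164; and Global well-posedness of sessile drop problem: 2D Navier--Stokes flow, arXiv:2606.22384.

\end{thebibliography}

\end{document}
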